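# Twisted Auxiliary Spaces and the Hydrodynamic Limit of the Heisenberg Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that generalized hydrodynamics is the Euler scaling limit of the unitary time evolution of the $XXX$-$\frac12$ Heisenberg chain. The only assumption on the initial states is a law of large numbers for the conserved charges generated by the fused transfer matrices. This law of large numbers then holds at every macroscopic time, and the limit profile is the unique weak solution of the hydrodynamic equations. We assume no local equilibrium, no string hypothesis and no completeness of Bethe vectors. The main tool is a twist of the product of two auxiliary spaces with complex conjugate spectral parameters. In the twisted basis the monodromy matrix is unitary, and it becomes block diagonal at the fusion point. This produces operators which are almost conserved on the Euler time scale and which determine the evolution.

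## 1 Introduction

The isotropic Heisenberg chain has the Hamiltonian
$$H=\sum_{n\in\mathbb Z}h_{n,n+1},\qquad h=P-1,$$
where $P$ is the permutation of $\mathbb C^2\otimes\mathbb C^2$. Its algebraic solution starts from the operators
$$R^{(j)}(z)=\frac{z+\frac i2+i\,\mathbf S\cdot\boldsymbol\sigma}{z+\frac i2(j+1)}\in \mathrm{End}(V_j\otimes\mathbb C^2),$$
where $\mathbf S$ is the spin $j/2$ acting in the auxiliary space $V_j=\mathbb C^{j+1}$. For an interval of sites $I=[n,n']$, the monodromy matrix $T=R^{(j)}_{n'}\cdots R^{(j)}_n$ defines the charges
$$\mathcal Q_j(z;I)=\frac1{2\pi i\,(j+1)}\,\mathrm{tr}_{V_j}\big(T(z)^{-1}\,\partial_zT(z)\big).\tag{1.1}$$
They are self-adjoint for real $z$, and $\mathcal Q_0=0$. Up to boundary terms, $-2\pi\mathcal Q_1(0;I)$ is the energy contained in $I$, and the derivatives of $\mathcal Q_1$ at $z=0$ are the higher local charges. The full family (1.1) is an interval version of the quasi-local charges of Ilievski, Medenjak and Prosen [13].

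Maillet and Sanchez de Santos [18] showed that a Drinfel'd twist makes the monodromy matrix symmetric in its inhomogeneity parameters. They proposed the resulting basis as a route to correlation functions, and for the ground state this was carried out in [15]. Evolution over long real times has been much harder to reach.

The expected answer, on scales where distance and time are both of order $N\to\infty$, is the *generalized hydrodynamics* of Castro-Alvaredo, Doyon and Yoshimura [8] and of Bertini, Collura, De Nardis and Fagotti [4]. To state it, put
$$a_j(\lambda)=\frac1{2\pi}\frac{j}{\lambda^2+j^2/4},\qquad s(\lambda)=\frac1{2\cosh\pi\lambda},$$
with $a_0=0$. Writing $*$ for convolution in $\lambda$, we have
$$a_j=\delta_{j1}s+s*(a_{j-1}+a_{j+1}).\tag{1.2}$$
The local state is described by the hole densities $\rho^h_j(\lambda;x,t)$ and total densities $\rho^t_j(\lambda;x,t)$ of Takahashi [22], with $j\ge1$ and $\rho_0^h=0$. They should obey
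$$\rho^t_j=\delta_{j1}s+s*(\rho^h_{j-1}+\rho^h_{j+1}),\tag{1.3}$$
$$v_j\rho^t_j=-\delta_{j1}s'+s*(v_{j-1}\rho^h_{j-1}+v_{j+1}\rho^h_{j+1}),\tag{1.4}$$
$$\partial_t\rho^h_j+\partial_x(v_j\rho^h_j)=0.\tag{1.5}$$
The string densities $\rho_j=\rho_j^t-\rho_j^h$ then satisfy the familiar equation $\partial_t\rho_j+\partial_x(v_j\rho_j)=0$.

The usual derivation assumes that the chain stays locally in a generalized Gibbs state, and uses a formula for the mean currents in such states. That formula has been derived for Bethe eigenstates [6, 19] and for generalized Gibbs states [20]. These results do not show that the time evolution follows (1.3)–(1.5). Dynamical results exist for classical systems: hard rods [5], the box-ball system [10], and the effective velocities of the Toda lattice [1]. To our knowledge, generalized hydrodynamics has not been derived from the dynamics of any interacting quantum system.

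We give such a derivation for the Heisenberg chain. For a state $\varphi$ of the infinite chain, let $\varphi^\tau$ be the state at time $\tau$. We say that observables $Z_N$ *converge to the number $c$ in the states $\varphi_N$* if
$$\varphi_N\big((Z_N-c)^\dagger(Z_N-c)\big)\to0 .$$
Put $I_N(x,x')=\{n: Nx<n\le Nx'\}$.

**Theorem 1.1.** *Let $\varphi_N$ be states of the infinite chain. Suppose that for all $j\geq 1$, $\lambda\in\mathbb R$ and $x<x'$, the observables $N^{-1}\mathcal Q_j(\lambda;I_N(x,x'))$ converge to a number in the states $\varphi_N$.*

*Then there is a unique weak solution of (1.3)–(1.5), in the sense of Definition 2.1, such that for every $t\in\mathbb R$ and all $j,\lambda,x,x'$,*
$$\frac1N\,\mathcal Q_j\big(\lambda;I_N(x,x')\big)\longrightarrow\int_x^{x'}s*\big(a_j-\rho_j^h(\,\cdot\,;u,t)\big)(\lambda)\,du\qquad\text{in the states }\varphi_N^{Nt}.\tag{1.6}$$
*The initial value of this solution is determined by (1.6) at $t=0$, and no other weak solution has that initial value. The velocities satisfy $|v_j|\le\pi$. The convergence (1.6) also holds for all derivatives in $\lambda$.*

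In particular, the energy density $h_{n,n+1}$ and the energy current $i[h_{n-1,n},h_{n,n+1}]$ have the deterministic macroscopic profiles
$$-2\log2+2\pi\int s\,\rho_1^h\,d\lambda\qquad\text{and}\qquad-2\pi\int s'\rho_1^h\,d\lambda .$$
The hypothesis covers junctions of Gibbs states at different temperatures. It also covers pure states far from local equilibrium, such as a Néel state next to a ferromagnetic one.

The idea of the proof is the following. By string-charge duality [14], the hole density is a boundary value of the charges attached to the auxiliary space $V_j(\lambda+iy)\otimes V_j(\lambda-iy)$ as $y\to\frac12$. We twist this product by a square root of its $R$-matrix. In the twisted basis the projector on the singlet almost commutes with transport along the chain and with time evolution. It multiplies the density and the current by the same factor, which is why holes and particles have the same velocity. We turn this observation into an operator estimate, which shows that
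$$\int\rho_j(\lambda;x,t)\,e^{i\omega U_j(\lambda;x,t)}\,dx,\qquad \partial_xU_j=\rho_j^t,$$
is conserved in the limit for every $\omega$. These quantities determine the profile at time $t$.

Section 2 solves the hydrodynamic equations. Section 3 constructs the twist and derives norm estimates for the charges. Section 4 constructs the almost conserved operators. Section 5 proves Theorem 1.1 and applies it to the junction of two states.

## 2 The hydrodynamic equations

In this section we reduce (1.3)–(1.5) to a fixed point problem at each point $(x,t)$. The use of a primitive of $\rho^t$ as a coordinate is due to Doyon, Spohn and Yoshimura [11]. The fixed point formulation is due to Hübner and Doyon [12]. We need a version with infinitely many species and only measurable data, so we give the proof.

**Definition 2.1.** An *admissible datum* is a family of measurable functions $\rho^h_j(\lambda;x)$, bounded uniformly in $j$, such that $0\le\rho_j^h\le\rho^t_j$, where $\rho^t_j$ is given by (1.3).

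A *weak solution* consists of measurable functions $\rho^h_j$ and $v_j$ of $(\lambda;x,t)$, bounded uniformly in $j$, with two properties:

- Equations (1.3), (1.4) and the inequalities $0\le\rho^h_j\le\rho^t_j$ hold almost everywhere.
- For almost every $\lambda$ there are Lipschitz functions $K_j(\lambda;x,t)$ with $dK_j=\rho^h_j\,(dx-v_j\,dt)$.

The value of the solution at time $t$ is $\partial_xK_j(\lambda;x,t)$. Solutions with the same $dK_j$ are identified, since $v_j$ plays no role where $\rho^t_j=0$.

Given an admissible datum, choose primitives $K^0_j(\lambda;x)$ of $\rho_j^h$ in $x$, bounded in $(j,\lambda)$ for each $x$. Put $K_0^0=0$ and
$$U^0_j=\delta_{j1}xs+s*(K^0_{j-1}+K^0_{j+1}).$$
Since $0\le\partial_xK_j^0\le\partial_xU_j^0$, there are nondecreasing $1$-Lipschitz functions $G_j(\lambda,\cdot)$ on $\mathbb R$, measurable in $\lambda$, such that
$$K_j^0(\lambda;x)=G_j\big(\lambda,U_j^0(\lambda;x)\big).\tag{2.1}$$
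One choice is $G_j(\lambda,u)=\inf_x\{K^0_j(\lambda;x)+(u-U_j^0(\lambda;x))_+\}$. Fix any choice and put $G_0=0$. On bounded families $U=(U_j(\lambda))_{j\ge1}$ define
$$\Phi_{x,t}(U)_j=\delta_{j1}(xs+ts')+s*\big(G_{j-1}(U_{j-1})+G_{j+1}(U_{j+1})\big).\tag{2.2}$$

**Proposition 2.1.** *The map $\Phi_{x,t}$ has a unique bounded fixed point $U(x,t)$. The functions $K_j=G_j(U_j)$ define the unique weak solution with the given initial value, and $|v_j|\le\pi$. Its value at time $t$ on $[x,x']$ depends only on the datum on $[x-\pi|t|,\,x'+\pi|t|]$.*

*Proof —* The map $\Phi=\Phi_{x,t}$ preserves order. Suppose that $U$ and $V$ are bounded, with $U\le\Phi(U)$ and $V\ge\Phi(V)$. Put $d_j=\sup_\lambda(U_j-V_j)_+$ and $d_0=0$. Since $\int s=\frac12$, we have $2d_j\le d_{j-1}+d_{j+1}$. A bounded nonnegative convex sequence starting at $0$ vanishes, so $U\le V$. This comparison principle gives uniqueness of the fixed point.

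Since $|s'|\le\pi s$, we have $\Phi_{x,t}\le\Phi_{x',t'}$ whenever $x'-x\ge\pi|t'-t|$. Moreover $U^0(x)$ is fixed by $\Phi_{x,0}$. Monotone iteration therefore produces a fixed point with
$$U^0(x-\pi|t|)\le U(x,t)\le U^0(x+\pi|t|).$$
Only the values of $G_j$ in this range enter the equation. Together with uniqueness, this proves the statement on the domain of dependence.

The comparison principle gives $U(x,t)\le U(x',t')$ for $x'-x\ge\pi|t'-t|$. By (1.2) it also gives $U_j(x',t)\le U_j(x,t)+(x'-x)a_j$ for $x'\ge x$. Hence $U_j$ is Lipschitz, and
$$dU_j=\rho^t_j(dx-v_jdt),\qquad 0\le\rho^t_j\le a_j,\qquad |v_j|\le\pi .$$
Almost everywhere, $dK_j$ is a multiple of $dU_j$ by a factor in $[0,1]$. Differentiating the fixed point equation gives (1.3) and (1.4).

Conversely, take any weak solution with this initial value, and let $c>0$ bound its velocities. Normalize $K_j$ by $K_j(\lambda;x,0)=K^0_j(\lambda;x)$, and put
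$$U_j=\delta_{j1}(xs+ts')+s*(K_{j-1}+K_{j+1}).$$
Then $dU_j=\rho^t_j(dx-v_jdt)$, so $dU_j\wedge dK_j=0$ for almost every $\lambda$.

Consider two paths from $(x-c|t|,0)$ to $(x+c|t|,0)$: the straight one, and the broken line through $(x,t)$. By Stokes' formula, $\int f(U_j)\,dK_j$ is the same on both for every smooth $f$. Along both paths $K_j$ and $U_j-K_j$ are nondecreasing. So on each path $K_j$ is a function of $U_j$, and these integrals determine that function. It follows that $K_j=G_j(U_j)$ at $(x,t)$. Hence $U(x,t)$ is the fixed point of $\Phi_{x,t}$. $\square$

## 3 Twisted auxiliary spaces

This section contains the static part of the argument. We recall the properties of the $R$-matrices in Section 3.1 and introduce the twist in Section 3.2. In Section 3.3 we use it to estimate the charges in operator norm.

### 3.1 Lines and their $R$-matrices

**Definition 3.1.** A *line* is a finite dimensional Hilbert space $\mathcal A$ with a rational function $R(\lambda)\in\mathrm{End}(\mathcal A\otimes\mathbb C^2)$ satisfying Sutherland's relation [21],
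$$[h_{12},R_2R_1]=i\,(R_2R_1'-R_2'R_1).\tag{3.1}$$
Lower indices denote sites. The line is *unitary* if $R(\lambda)$ is unitary for real $\lambda$.

Each $R^{(j)}$ is a line, as follows from $(\boldsymbol\sigma_1\times\boldsymbol\sigma_2)P_{12}=i(\boldsymbol\sigma_1-\boldsymbol\sigma_2)$. Relation (3.1) is preserved by shifts of $\lambda$, by scalar factors, and by constant changes of basis in $\mathcal A$. It is also preserved by products of lines, where each factor always has its own auxiliary space.

For a line and an interval $I=[n,n']$ we write $T(I)=R_{n'}\cdots R_n$ and $Q(I)=-iT(I)^{-1}T(I)'$. If $I_1$ is adjacent to $I_2$ and lies to its left, then
$$Q(I_1\cup I_2)=Q(I_1)+T(I_1)^{-1}Q(I_2)\,T(I_1).\tag{3.2}$$

Put $\beta_j(\lambda)=\dfrac{\lambda-ij/2}{\lambda+ij/2}$, so that $\beta_j'/\beta_j=2\pi i\,a_j$. We use four standard facts. The first two are immediate from the definition of $R^{(j)}$.

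**(R1)** $R^{(j)}(z)$ equals $1$ on the subspace of total spin $\frac{j+1}2$ and $\beta_{j+1}(z)$ on its orthogonal complement. Hence $R^{(j)}(z)^\dagger=R^{(j)}(\bar z)^{-1}$ and $\mathcal Q_j(z;I)^\dagger=\mathcal Q_j(\bar z;I)$. For real $\lambda$ it also gives $\|\mathcal Q_j(\lambda;I)\|\le|I|$.

**(R2)** Let $t$ be transposition in $V_j$, and let $C$ satisfy $C\,\mathbf S^tC^{-1}=-\mathbf S$. Then
$$R^{(j)}(z-i)=\beta_j\big(z-\tfrac i2\big)\;C\,\big(R^{(j)}(z)^{-1}\big)^t\,C^{-1}.$$

**(R3)** [16, 9] There are $su(2)$-invariant rational maps $\check R_{jl}(w):V_j\otimes V_l\to V_l\otimes V_j$, regular for $|\mathrm{Im}\,w|<1$, such that $\check R_{lj}(-w)\check R_{jl}(w)=1$ and
$$\check R_{jl}(z-z')\,R^{(j)}(z)R^{(l)}(z')=R^{(l)}(z')R^{(j)}(z)\,\check R_{jl}(z-z').$$
On the component of $V_j\otimes V_j$ of total spin $k\in\{0,\dots,j\}$,
$$\check R_{jj}(w)=\prod_{r=k+1}^j\frac{r+iw}{r-iw}.\tag{3.3}$$

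**(R4)** [9] The product $R^{(j)}(\lambda+\frac i2)R^{(j)}(\lambda-\frac i2)$ is block triangular with respect to the singlet of $V_j\otimes V_j$ and its orthogonal complement. The singlet block is $\beta_j(\lambda)$. The other diagonal block is conjugate to $R^{(j-1)}(\lambda)R^{(j+1)}(\lambda)$ by a constant $su(2)$-invariant map.

### 3.2 The twist and its limit at the fusion point

Fix $j\ge1$, and let $\Pi$ be the projector on the singlet of $V_j\otimes V_j$. By (3.3), $\check R_{jj}(2iy)$ is positive definite for $|y|<\frac12$.

**Definition 3.2.** The twist is $F_y=\check R_{jj}(2iy)^{1/2}$. We define two lines,
$$W_y(\lambda)=\beta_j(\lambda)^{-1}\,F_y\,R^{(j)}(\lambda+iy)R^{(j)}(\lambda-iy)\,F_y^{-1},$$
$$Y(\lambda)=\beta_j(\lambda)^{-1}R^{(j-1)}(\lambda)R^{(j+1)}(\lambda).$$

**Proposition 3.1.** *The lines $Y$ and $W_y$ are unitary. The function*
$$\beta_j(\lambda)\Big(\big(\lambda+\tfrac i2(j+1)\big)^2+y^2\Big)W_y(\lambda)$$
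*is a monic matrix polynomial of degree two in $\lambda$, and its coefficients extend continuously to $0\le y\le\frac12$. At the endpoint,*
$$W_{1/2}=\Pi\oplus Y^\sharp,$$
*where the line $Y^\sharp$ acts on the range of $1-\Pi$ and is conjugate to $Y$ by a constant $su(2)$-invariant map.*

*Proof —* The line $Y$ is unitary by (R1). Let $z=\lambda+iy$ with $\lambda$ real, and put $R=R^{(j)}(z)R^{(j)}(\bar z)$. By (R1),
$$R^\dagger=\big(R^{(j)}(\bar z)R^{(j)}(z)\big)^{-1}.$$
So (R3) reads $R^\dagger F_y^2R=F_y^2$, which is the unitarity of $W_y$.

As $y\to\frac12$, the eigenvalue of $F_y$ on the singlet tends to $0$, and its other eigenvalues have positive limits. Hence both diagonal blocks of $W_y$ converge, and $\Pi W_y(1-\Pi)\to0$. The two off-diagonal blocks of a unitary matrix have the same Hilbert–Schmidt norm, so $(1-\Pi)W_y\Pi\to0$ as well.

This convergence holds for every real $\lambda$, hence for the coefficients of the polynomial. Fact (R4) identifies the limit. $\square$

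**Remark 3.1.** By (R3), $W_y=W_{-y}$. The twisted product is therefore symmetric in its two spectral parameters, as the monodromy matrix is in the $F$-basis of [18]. We use a positive twist in place of a triangular one because it also makes the product unitary.

### 3.3 Norm estimates for the charges

Let $\mathcal S=\{z:|\mathrm{Im}\,z|<\frac12\}$. Below, $O(1)$ denotes an operator whose norm is bounded independently of the intervals involved.

**Proposition 3.2.** *Let $T=T(I)$ be the monodromy matrix of a product $R=R^{(j_1)}(z_1)\cdots R^{(j_p)}(z_p)$. The following estimates hold locally uniformly for spectral parameters in $\mathcal S$.*

*(a) For every operator $X$ on the auxiliary space, $T^{-1}XT=O(1)$ and $TXT^{-1}=O(1)$.*

*(b) For every $r$, $\ -iT^{-1}\partial_{z_r}T=2\pi\mathcal Q_{j_r}(z_r;I)+O(1)$.*

*(c) For adjacent intervals, $\mathcal Q_j(z;I_1\cup I_2)=\mathcal Q_j(z;I_1)+\mathcal Q_j(z;I_2)+O(1)$. In particular $\mathcal Q_j(z;I)=O(|I|)$.*

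*Proof —* (a) Let $\bar R$ be a second copy of $R$, with parameters $\bar z_r$ and monodromy matrix $\bar T$. Any two of the $2p$ parameters differ by less than $1$ in imaginary part. By (R3), the factors of $\bar RR$ can therefore be reordered into conjugate pairs by a change of basis in the auxiliary space.

By Proposition 3.1, $\bar TT$ is then conjugate to a unitary operator. The conjugating matrix is continuous in the $z_r$ and independent of $I$. So $\bar TT$ and its inverse are $O(1)$, and the same holds for $T\bar T$. Since $X$ commutes with $\bar T$,
$$T^{-1}XT=(\bar TT)^{-1}X(\bar TT),\qquad TXT^{-1}=(T\bar T)X(T\bar T)^{-1}.$$

(b) First let $p=1$, with $Q=-iT^{-1}\partial_zT$. Let $\hat T$ be the monodromy matrix of $R^{(j)}(z')R^{(j)}(z)$, and let $X$ act on the second auxiliary factor. Then
$$\partial_z\big(\hat TX\hat T^{-1}\big)=i\,\hat T\,[Q,X]\,\hat T^{-1}.$$
The left side is $O(1)$, by (a) for two factors and Cauchy's estimate. At $z'=\bar z$ both $\hat T$ and its inverse are $O(1)$. Hence $[Q,X]=O(1)$. Averaging $XQX^{-1}$ over unitary $X$ gives
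$$Q(I)=2\pi\mathcal Q_j(z;I)+O(1).\tag{3.4}$$

For general $p$, (R3) gives $T=M^{-1}\tilde TM$. Here the $r$-th factor has been moved to the far right in $\tilde T$, and $M$ is a holomorphic invertible matrix on the auxiliary space. With $m=M^{-1}\partial_{z_r}M$,
$$T^{-1}\partial_{z_r}T=M^{-1}\big(\tilde T^{-1}\partial_{z_r}\tilde T\big)M+m-T^{-1}mT.$$
The bracket equals $iQ$ for the single line $R^{(j_r)}(z_r)$. Now apply (3.4) and (a).

(c) Insert (3.4) into (3.2). The operator $\mathcal Q_j(z;I_2)$ commutes with $T(I_1)$. The remainder in $Q(I_2)$ is a sum of $(j+1)^2$ products of an auxiliary matrix and a bounded operator on $I_2$. By (a) it stays $O(1)$ after conjugation by $T(I_1)$. $\square$

For real $\lambda$ and $0\le y<\frac12$ we define the self-adjoint operators
$$\mathcal U_j(\lambda;I)=a_j(\lambda)|I|-\mathcal Q_{j-1}(\lambda;I)-\mathcal Q_{j+1}(\lambda;I),$$
$$\mathcal K_{j,y}(\lambda;I)=a_j(\lambda)|I|-\mathcal Q_j(\lambda+iy;I)-\mathcal Q_j(\lambda-iy;I).$$
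They will measure the total density and the hole density. By Proposition 3.2(b),
$$Q_Y(I)=-2\pi\,\mathcal U_j(\lambda;I)+O(1),\qquad Q_{W_y}(I)=-2\pi\,\mathcal K_{j,y}(\lambda;I)+O_y(1).\tag{3.5}$$
The last bound depends on $y$. For this reason we always let the intervals grow before letting $y\to\frac12$.

**Proposition 3.3.** *Fix $j$ and a real $\lambda$.*

*(a) $\|\mathcal K_{j,y}(\lambda;I)\|\le C_j|I|+O_y(1)$, where $C_j$ is independent of $\lambda$ and $y$.*

*(b) $\mathcal U_j(\lambda;I)\ge-C$, where $C$ is independent of $I$.*

*(c) For each $\delta>0$ and each $y$ close enough to $\frac12$, there is $C'$ such that, for all $I$,*
$$-\delta|I|-C'\le\mathcal K_{j,y}(\lambda;I)\le\mathcal U_j(\lambda;I)+\delta|I|+C'.$$

*Proof —* (a) By Proposition 3.1, $\|W_y'(\lambda)\|$ is bounded uniformly in $y$ and in real $\lambda$. Use unitarity and (3.5).

(b) The function $Y(w)$ is holomorphic and bounded in the strip $-\frac12\le\mathrm{Im}\,w\le0$. Its monodromy matrix $T_Y$ has norm $1$ on the upper edge.

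On the lower edge, $z=w+\frac i2$ is real. By (R4), $T_Y(w)$ is conjugate to a diagonal block of the monodromy matrix of $\beta_j(w)^{-1}R^{(j)}(z)R^{(j)}(z-i)$. By (R2), the auxiliary matrix entries of the latter are fixed linear combinations of products $T_{ab}\,(T^{-1})_{cd}$, where $T$ is the unitary monodromy matrix of $R^{(j)}(z)$. Hence $\|T_Y\|\le C_0$ on the lower edge, with $C_0$ depending only on $j$.

The three lines theorem gives $\|T_Y(\lambda-ir)\|\le C_0^{2r}$ for $0\le r\le\frac12$. As $r\to0$,
$$T_Y(\lambda-ir)=T_Y(\lambda)\big(1+rQ_Y+o(r)\big).$$
So $Q_Y\le2\log C_0$, and (3.5) gives (b).

(c) Let $J$ be an interval of length $\ell$. By Proposition 3.1 and (3.5),
$$-\tfrac1{2\pi}Q_{W_{1/2}}(J)=(1-\Pi)\,\mathcal U_j(\lambda;J)+O(1),$$
and $\Pi$ commutes with $\mathcal U_j(\lambda;J)$. By (b) and continuity in $y$, there is $C_1$, independent of $\ell$, such that
$$-C_1\le-\tfrac1{2\pi}Q_{W_y}(J)\le\mathcal U_j(\lambda;J)+C_1$$
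whenever $\frac12-y$ is small enough in terms of $\ell$.

Cut $I$ into blocks of length $\ell$ and a remainder, and use (3.2). The monodromy matrix of the sites to the left of a block $J$ is unitary and commutes with $\mathcal U_j(\lambda;J)$. So the inequalities can be conjugated by it and summed over the blocks. By Proposition 3.2(c), the sum of the $\mathcal U_j(\lambda;J)$ differs from $\mathcal U_j(\lambda;I)$ by $O(|I|/\ell+\ell)$. Take $\ell$ large and use (3.5). $\square$

## 4 Almost conserved operators

We now turn to the dynamics. Section 4.1 constructs an approximate local conservation law by a finite dimensional computation. Section 4.2 sums it over the chain.

Throughout, $j$ and a real $\lambda$ are fixed. For real $\mu,\kappa$ and $0\le y\le\frac12$, consider the unitary line
$$R^{\sigma}=W_y(\lambda+\mu)\,Y(\lambda+\kappa),\qquad\sigma=(\mu,\kappa).$$
Let $\mathcal A$ be its auxiliary space and $\Omega\in\mathcal A$ the unit vector of highest weight. We omit the superscript when $\sigma=0$, and we write $\kappa$ for $(0,\kappa)$.

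### 4.1 A local conservation law

By (3.1), the two expressions
$$k_{01}=R_0h_{01}R_0^{-1}+iR_0'R_0^{-1}=R_1^{-1}h_{01}R_1+iR_1^{-1}R_1'$$
agree. They define a self-adjoint operator on $\mathcal A$ and the sites $0,1$. It is the coupling of an integrable impurity, as in [2]. Put $H_n=H-h_{n,n+1}+k_{n,n+1}$. The two expressions for $k$ show that
$$R_nH_{n-1}=H_nR_n.\tag{4.1}$$
We define $k^\sigma$ and $H_n^\sigma$ from $R^\sigma$ in the same way. Note that
$$k^\sigma\,(\Omega\otimes\uparrow\uparrow)=\epsilon_\sigma\,(\Omega\otimes\uparrow\uparrow),\qquad\epsilon_\sigma=2\pi\big(a_j(\lambda+\mu)+a_j(\lambda+\kappa)\big).\tag{4.2}$$

**Definition 4.1.** A *$0$-form* is an operator $g$ on $\mathcal A$. A *$1$-form* is a pair $(A,B)$, where $A$ acts on $\mathcal A$ and the site $0$, and $B$ acts on $\mathcal A$ and the sites $0,1$. We set
$$d_\sigma g=\Big(g-R_0\,g\,(R_0^\sigma)^{-1},\ \ i\big(k_{01}g-g\,k^\sigma_{01}\big)\Big),$$
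$$d_\sigma(A,B)=i\big(H_0A-AH_0^\sigma\big)-B_{01}+R_0B_{-1,0}(R_0^\sigma)^{-1}.$$

The last operator acts on $\mathcal A$ and the sites $-1,0,1$ only. By (4.1), $d_\sigma d_\sigma g=0$. The two components of $d_\sigma g$ play the roles of a space derivative and a time derivative. A closed $1$-form is a local conservation law.

Differentiate $d_\sigma d_\sigma1=0$ at $\sigma=0$ and use $d_01=0$. This shows that the two forms
$$\theta=-i\,\partial_\mu d_\sigma1\big|_{\sigma=0}=\big(-i(\partial_\mu R)R^{-1},\,-\partial_\mu k\big),$$
$$\xi=-i\,\partial_\kappa d_\sigma1\big|_{\sigma=0}=\big(-i(\partial_\kappa R)R^{-1},\,-\partial_\kappa k\big)$$
satisfy $d_0\theta=d_0\xi=0$.

**Lemma 4.1.** *There is an $su(2)$-invariant $0$-form $g$ such that, at $y=\frac12$,*
$$\theta-\xi+d_0g=-\Pi\,\xi .$$

*Proof —* At $y=\frac12$, the projector $\Pi$ commutes with $R^\sigma$ and $k^\sigma$. On the range of $\Pi$ these operators do not depend on $\mu$. So $\theta=0$ there, and we take $g=0$ there.

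On the complementary block, $R^\sigma=Y^\sharp(\lambda+\mu)Y(\lambda+\kappa)$. Identify $Y^\sharp$ with $Y$, and exchange the two copies of $Y$ by four maps of type (R3). This gives
$$R^{(0,r)}=M(r)\,R^{(r,0)}\,M(r)^{-1},$$
where $M(r)$ is invariant and independent of $\lambda$. We have $M(0)=1$, because $\check R_{ll}(0)=1$ and $\check R_{j-1,j+1}(0)\check R_{j+1,j-1}(0)=1$. The same conjugation relates $k^{(0,r)}$ to $k^{(r,0)}$.

Differentiating at $r=0$, with $m=M'(0)$, gives
$$\xi-\theta=\big(-i(m-RmR^{-1}),\ [k,m]\big)=d_0(-im).$$
We take $g=-im$ on this block. $\square$

With this fixed $g$, define for $0\le y\le\frac12$ and $|\kappa|\le1$ the $1$-form
$$\alpha=(A,B)=\theta-\xi+d_0g+\Pi\Big(\xi-\frac{d_\kappa1}{i\kappa}\Big).\tag{4.3}$$
The last bracket is smooth in $\kappa$ and is $O(\kappa)$.

**Proposition 4.1.** *There is a function $\eta(y)$, tending to $0$ as $y\to\frac12$, such that*
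$$\|d_\kappa\alpha\|\le\eta(y)\,|\kappa|\qquad\text{for }|\kappa|\le1 .$$
*Moreover $B\,(\Omega\otimes\uparrow\uparrow)=0$.*

*Proof —* By Proposition 3.1, $d_\kappa\alpha$ and its derivative in $\kappa$ are continuous on $[0,\frac12]\times[-1,1]$.

At $\kappa=0$ we have $\alpha=\theta-\xi+d_0g$, which is closed. So $\kappa^{-1}d_\kappa\alpha$ is continuous on this rectangle.

At $y=\frac12$, Lemma 4.1 gives
$$\alpha=-\frac{\Pi\,d_\kappa1}{i\kappa}=-\frac{d_\kappa\Pi}{i\kappa},$$
so $d_\kappa\alpha=0$ for every $\kappa$. Uniform continuity now gives the estimate.

All the operators in (4.3) commute with the total $S^z$, so $\Omega\otimes\uparrow\uparrow$ is an eigenvector of each of them. By (4.2), the second components of $\theta$ and $\xi$ have the same eigenvalue. The commutator $[k,g]$ has eigenvalue $0$. Finally $\Pi\Omega=0$. $\square$

The factor $|\kappa|$ is essential. We will take $\kappa$ of order $1/N$, sum over a number of sites of order $N$, and integrate over a time of order $N$.

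To control one boundary term, we need the fact that a long stretch of up spins resets the auxiliary space.

**Lemma 4.2.** *Fix $y<\frac12$. Restrict $T^\kappa([1,n])$ to $\mathcal A\otimes\uparrow\cdots\uparrow$. Up to an error $O(e^{-c_0n})$ in operator norm, it maps into the subspace where the auxiliary vector is $\Omega$ and the spin at site $n$ is up. The constant $c_0>0$ and the bound are uniform for $|\kappa|\le1$.*

*Proof —* The entry $R_{\uparrow\uparrow}=\langle\uparrow|R^\kappa|\uparrow\rangle$ preserves the weight in $\mathcal A$, and $\langle\downarrow|R^\kappa|\uparrow\rangle$ raises it. Both are contractions.

After undoing the twist, $R_{\uparrow\uparrow}$ is triangular in the lexicographically ordered product basis of the four factors $V_{j_r}$. Its diagonal entries have moduli
$$\prod_r\frac{|z_r+\frac i2+im_r|}{|z_r+\frac i2(j_r+1)|},\qquad|m_r|\le\frac{j_r}2,$$
where $z_r\in\mathcal S$ are the four spectral parameters. These moduli are less than $1$ unless every $m_r=j_r/2$. So $R_{\uparrow\uparrow}$ has spectral radius less than $1$ on $\Omega^\perp$, uniformly in $\kappa$.

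The weight can be raised at most $D=\sum_r j_r$ times. Hence only $O(n^D)$ spin configurations can be produced on the first $n-1$ sites. Each component that does not end in $\Omega$ contains a run of at least $n/(D+1)-1$ consecutive factors $R_{\uparrow\uparrow}$ acting in $\Omega^\perp$. These components are therefore exponentially small. The last factor $R^\kappa_n$ multiplies $\Omega\otimes\uparrow$ by a phase. $\square$

### 4.2 Conservation on the Euler scale

We use the Lieb–Robinson bound in the following form [17, 7]. There are constants $c,C$ such that, if $Z$ is supported in an interval $I$, then $e^{iH\tau}Ze^{-iH\tau}$ is within
$$C\,|I|\,\|Z\|\,e^{c|\tau|-d}\tag{4.4}$$
of an operator supported at distance at most $d$ from $I$.

Fix $t\in\mathbb R$ and positive integers $L_0$ and $L\ge L_0+c|t|+2$. Let $\psi_N$ be unit vectors in which all spins outside $I_N(-L_0,L_0)$ are up. We allow a spectator tensor factor, so that mixed states are included. All the Hamiltonians below preserve the total weight and are bounded on the sectors that occur.

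Put $\psi_N(\tau)=e^{-iH\tau}\psi_N$. The all-up state is stationary, so (4.4) has the following consequence.

**(V)** For $|\tau|\le N|t|$, the probability in $\psi_N(\tau)$ of finding a down spin outside $I_N(-L+1,L-1)$ is $O(e^{-N})$.

Let $n_0=-LN$ and $I_n=(n_0,n]$. For $\omega\in\mathbb R$ and $y<\frac12$ define
$$\mathcal D_n=\mathcal U_j(\lambda;I_n)-\mathcal K_{j,y}(\lambda;I_n),\qquad E_n=\exp\Big(\frac{i\omega}N\,\mathcal U_j(\lambda;I_n)\Big),$$
$$Z_N=\frac1N\sum_{n_0<n\le LN}(\mathcal D_n-\mathcal D_{n-1})\,E_n.\tag{4.5}$$
By Proposition 3.2(c),
$$\mathcal D_n-\mathcal D_{n-1}=O(1),\qquad E_n-E_{n-1}=O(1/N).\tag{4.6}$$

**Proposition 4.2.** *Suppose that $\|(Z_N-\zeta)\psi_N\|\to0$ for a number $\zeta$. Then*
$$\limsup_{N\to\infty}\Big\|\Big(e^{i\omega a_j'(\lambda)t}Z_N-\zeta\Big)\psi_N(Nt)\Big\|\le L\,|\omega t|\;\eta(y).$$

*Proof —* Put $\kappa=-\omega/(2\pi N)$. Let $T_n^\sigma$ be the monodromy matrix of $R^\sigma$ on $I_n$. With $\alpha=(A,B)$ as in (4.3), set
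$$M=\sum_{n_0<n\le LN}T_n^\dagger A_nT_n^\kappa .$$
In this proof the constants in $O(\cdot)$ may depend on $y$.

*Step 1: $M=2\pi NZ_N+O(1)$.*

Since $Y$ is the right-hand factor of $R^\sigma$, the operator $T_n^\dagger T_n^\kappa$ involves only the monodromy matrix of $Y$. For $\kappa'=O(1/N)$, (3.5) and Cauchy's estimate for $\mathcal U_j$ give
$$Q_Y(\lambda+\kappa';I_n)=-2\pi\,\mathcal U_j(\lambda;I_n)+O(1).$$
Integrating in $\kappa'$ from $0$ to $\kappa$, we obtain $T_n^\dagger T^\kappa_n=E_n+O(1/N)$.

Let $A^0$ be the first component of $\theta-\xi+d_0g$, and put $\nu_n=T_n^\dagger A^0_nT_n$. Since $A=A^0+O(\kappa)$, we have
$$M=\sum_n\nu_nE_n+O(1).$$
The partial sums of $\nu_n$ telescope, and Proposition 3.2(b) gives
$$\sum_{n_0<m\le n}\nu_m=-iT_n^\dagger(\partial_\mu-\partial_\kappa)T^\sigma_n\big|_{\sigma=0}+T_n^\dagger gT_n-g=2\pi\mathcal D_n+O(1).$$
Summation by parts, using (4.6), proves the claim.

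*Step 2: the evolution with the impurity at the left end.*

By (V) and (4.2), $H^\sigma_{n_0}-H$ acts on $\Omega\otimes\psi_N(\tau)$ as the number $\epsilon_\sigma$, up to an exponentially small error. Duhamel's formula gives, for $|\tau|\le N|t|$,
$$e^{-iH_{n_0}^\sigma\tau}\,\Omega\otimes\psi_N=e^{-i\epsilon_\sigma\tau}\,\Omega\otimes\psi_N(\tau)+O(e^{-N/3}).\tag{4.7}$$

*Step 3: the conservation law.*

By (4.1) and Definition 4.1,
$$i\big(H_{n_0}M-MH^\kappa_{n_0}\big)=\sum_{n_0<n\le LN}T_n^\dagger(d_\kappa\alpha)_nT_n^\kappa+T_{LN}^\dagger B_{LN,LN+1}T^\kappa_{LN}-B_{n_0,n_0+1}.$$
By Proposition 4.1, the sum has norm at most $2LN|\kappa|\,\eta(y)\le L|\omega|\,\eta(y)$.

Both boundary terms are exponentially small on $\Omega\otimes\psi_N(\tau)$, because $B$ annihilates $\Omega\otimes\uparrow\uparrow$. At the left end this follows from (V). At the right end it follows from (V) and Lemma 4.2, applied to the last $N$ sites.

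Integrate over $\tau$ from $0$ to $Nt$, using (4.7). We get
$$\Big\|\Big(e^{iH_{n_0}Nt}Me^{-iH^\kappa_{n_0}Nt}-M\Big)\,\Omega\otimes\psi_N\Big\|\le NL|\omega t|\,\eta(y)+o(1).$$
By Step 1 and the hypothesis,
$$M\,\Omega\otimes\psi_N=2\pi N\zeta\;\Omega\otimes\psi_N+o(N).$$
Insert this, multiply by $e^{-iH_{n_0}Nt}$, and use (4.7) for $\sigma=0$ and for $\sigma=\kappa$. Then divide by $2\pi N$ and use Step 1 again. Since $(\epsilon_0-\epsilon_\kappa)Nt\to\omega a_j'(\lambda)t$, the proposition follows. $\square$

## 5 The hydrodynamic limit

It remains to pass from operators to profiles. At a fixed time the rescaled charges commute in the limit, so they have joint limit distributions. We show that these distributions are concentrated on the fixed point of Section 2.

### 5.1 Macroscopic profiles

Consider the $C^*$-algebra of bounded sequences of observables, modulo sequences tending to $0$ in norm. Let $X_j(z;x,x')$ be the class of $N^{-1}\mathcal Q_j(z;I_N(x,x'))$, for $z\in\mathcal S$. By Proposition 3.2(c), these classes are additive in the interval, Lipschitz in $x$ and $x'$, and holomorphic in $z$.

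They also commute. Indeed, each rescaled charge is within $O(1/\ell+\ell/N)$ of a rescaled sum of charges of blocks of length $\ell$. The commutator of two such sums is $O(\ell/N)$. Let $N\to\infty$ and then $\ell\to\infty$.

Hence these classes generate a separable commutative unital $C^*$-algebra $\mathfrak A$. The limit of any sequence of states along a free ultrafilter defines a probability measure on the characters of $\mathfrak A$. We call it a *limit law*. A sequence representing an element of $\mathfrak A$ converges to $c$ in the given states if and only if this element equals $c$ almost surely under every limit law.

**Proposition 5.1.** *For each character $\chi$ of $\mathfrak A$ there is a unique admissible datum $\rho^h$ such that, for real $\lambda$,*
$$\chi\big(X_j(\lambda;x,x')\big)=\int_x^{x'}s*\big(a_j-\rho^h_j(\,\cdot\,;u)\big)(\lambda)\,du.\tag{5.1}$$
*The value of $\chi$ on $N^{-1}\mathcal U_j(\lambda;I_N(x,x'))$ is $\int_x^{x'}\rho^t_j\,du$. For almost every $\lambda$, its value on $N^{-1}\mathcal K_{j,y}(\lambda;I_N(x,x'))$ tends to $\int_x^{x'}\rho^h_j\,du$ as $y\to\frac12$, locally uniformly in $x,x'$.*

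*Proof —* By Proposition 3.3(a), the harmonic function $2\,\mathrm{Re}\,\chi(X_j(z;x,x'))$ is bounded on $\mathcal S$ by a constant times $x'-x$. It is even in $\mathrm{Im}\,z$.

By Fatou's theorem it has boundary values for almost every $\lambda$. This holds first for rational $x,x'$, and then locally uniformly in $x,x'$ by the Lipschitz bound. The boundary values are additive and Lipschitz in the interval. We can therefore write them as $\int_x^{x'}(a_j-\rho^h_j)\,du$, which defines $\rho^h_j$ and proves the statement on $\mathcal K_{j,y}$.

Formula (5.1) is the Poisson formula for the strip, evaluated on its middle line. It determines $\rho^h_j$, because the Fourier transform of $s$ has no zeros. The statement on $\mathcal U_j$ follows from (5.1), (1.2) and (1.3).

Proposition 3.3(c) gives $0\le\rho^h_j\le\rho^t_j$. The bound in (R1) shows that $\rho_j^t$ is bounded uniformly in $j$. $\square$

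### 5.2 Proof of Theorem 1.1

By hypothesis and holomorphy in $z$, all limit laws of $\varphi_N$ are concentrated on one and the same character $\chi_0$. Proposition 5.1 gives the initial datum, and Proposition 2.1 gives the weak solution. We have to prove (1.6).

*Reduction to finitely many down spins.*

Fix $t$ and $x<x'$, and take an integer
$$L_0>\max(|x|,|x'|)+(c+\pi)|t|+1 .$$
Replace $\varphi_N$ by its restriction to $I_N(-L_0,L_0)$, completed by up spins outside. By (4.4), this changes the moments of the left side of (1.6), and of its derivatives in $\lambda$, by $o(1)$.

The new states still satisfy the hypothesis of the theorem. Indeed, by (R1), the operator $Q(I)$ of the line $R^{(j)}$ annihilates the product of the highest auxiliary vector and the all-up vector. So by (3.4), $\mathcal Q_j(z;I)$ is $O(1)$ on the all-up vector.

The new datum equals the old one on $[-L_0,L_0]$, and it has $\rho_j^h=\rho_j^t=a_j$ outside. By the domain of dependence in Proposition 2.1, the right side of (1.6) is unchanged. We may therefore work in the setting of Section 4.2.

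*The profile at time $t$.*

Let $\chi$ be a random character distributed according to a limit law of $\varphi_N^{Nt}$. Let $\rho^h,\rho^t$ be its densities from Proposition 5.1. For $|u|\le L$ put
$$U_j(\lambda;u)=\int_{-L}^u\rho^t_j-La_j+ta_j',\qquad K_j(\lambda;u)=\int_{-L}^u\rho^h_j-La_j+ta'_j,$$
and $D_j=U_j-K_j$. Define $U_j^0,K_j^0,D_j^0$ in the same way from $\chi_0$, with $t=0$ and for all real $u$. By (1.2) and (1.3),
$$U_j=\delta_{j1}(us+ts')+s*(K_{j-1}+K_{j+1}).\tag{5.2}$$

*The conserved measures.*

Let $D_{j,y}(\lambda;u)$ be the value of $\chi$ on $N^{-1}(\mathcal U_j-\mathcal K_{j,y})(\lambda;I_N(-L,u))$. Define $D^0_{j,y}$ in the same way from $\chi_0$.

By (4.6), grouping the sum (4.5) into $m$ equal blocks and freezing $E_n$ on each block changes $Z_N$ by $O(1/m)$. Hence the class of $Z_N$ lies in $\mathfrak A$, and its value on a character is the corresponding Stieltjes integral. In the initial states $Z_N$ converges to its value on $\chi_0$, so Proposition 4.2 applies. After removing the common phase $e^{i\omega La_j}$, it reads
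$$\mathbb E\,\Big|\int_{-L}^Le^{i\omega U_j}\,dD_{j,y}-\int_{-L}^Le^{i\omega U^0_j}\,dD^0_{j,y}\Big|^2\le\big(L|\omega t|\,\eta(y)\big)^2 .$$

Now let $y\to\frac12$. The functions $D_{j,y}$ are uniformly Lipschitz in $u$. By Proposition 5.1 they converge uniformly to $D_j$ for almost every pair $(\chi,\lambda)$, and the same holds at time $0$. Take $\omega$ rational and use Fubini's theorem. We conclude that almost surely, for all $j$ and almost all $\lambda$,
$$\int_{-L}^Le^{i\omega U_j}\,dD_j=\int_{-L}^Le^{i\omega U_j^0}\,dD^0_j\qquad\text{for all }\omega.$$
Thus the image of the measure $dD_j$ under $U_j$ equals the image of $dD^0_j$ under $U_j^0$.

*Identification with the fixed point.*

Let $f_j(\lambda,\cdot)$ be the distribution function of this common image measure. It depends only on the initial datum. It is nondecreasing and $1$-Lipschitz, because $0\le dD^0_j\le dU^0_j$.

We also have $0\le dD_j\le dU_j$ and $D_j(\lambda;-L)=0$. So $U_j$ is nondecreasing, and $D_j$ is constant wherever $U_j$ is. It follows that $D_j=f_j(U_j)$ on $[-L,L]$. Likewise $D^0_j=f_j(U^0_j)$, and this holds on all of $\mathbb R$ because $dD_j^0$ vanishes outside $[-L_0,L_0]$.

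Hence $G_j(\lambda,w)=w-f_j(\lambda,w)$ is a valid choice in (2.1), and $K_j=G_j(U_j)$. Equation (5.2) now says that the bounded family $(U_j(\cdot\,;u))_j$ is a fixed point of $\Phi_{u,t}$. By Proposition 2.1, $K_j$ coincides almost surely with the function $K_j(\lambda;u,t)$ of the weak solution, for $|u|\le L$.

This holds for every limit law, so (5.1) gives (1.6). The derivatives in $\lambda$ of $X_j(\lambda;x,x')$ belong to $\mathfrak A$, and their values on a character are the derivatives of (5.1). They therefore converge as well. $\square$

### 5.3 The junction of two states, and outlook

By Proposition 3.2(c), $\mathcal Q_j(\lambda;I)/|I|$ is within $O(1/\ell+\ell/|I|)$ of the average over $I$ of the translates of $\mathcal Q_j(\lambda;[1,\ell])/\ell$. The hypothesis of Theorem 1.1 therefore follows from a law of large numbers for strictly local observables. It holds for product states with a piecewise continuous macroscopic profile. It also holds for junctions of ergodic states that are translation invariant or periodic. Gibbs states at any positive temperature are of this kind [3].

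For a junction of two states we recover the formula proposed in [4, 8].

**Corollary 5.1.** *Let the initial state be the product of the restrictions, to $n\le0$ and to $n>0$, of two ergodic translation invariant states with densities $\rho^{h,-}$ and $\rho^{h,+}$. For $t>0$ the limit profile depends only on $x/t$. Almost everywhere on the set where $\rho^t_j>0$,*
$$\frac{\rho^h_j}{\rho^t_j}(\lambda;x,t)=\frac{\rho_j^{h,\pm}}{\rho_j^{t,\pm}}(\lambda)\qquad\text{if}\quad\pm\big(x-v_j(\lambda;x,t)\,t\big)>0 .$$

*Proof —* Normalize $K^0_j$ to vanish at $x=0$. Then $G_j(\lambda,\cdot)$ can be taken linear on each half-line, with slopes $\rho_j^{h,\pm}/\rho_j^{t,\pm}$. If a denominator vanishes, $U_j$ never takes the corresponding sign, and we set that slope to $0$.

By uniqueness of the fixed point, $U_j$ is positively homogeneous of degree one in $(x,t)$. Euler's relation gives $U_j=\rho^t_j\,(x-v_jt)$. The formula follows by differentiating $K_j=G_j(U_j)$. $\square$

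**Remark 5.1.** Theorem 1.1 concerns the $su(2)$-invariant charges (1.1), on which the equations (1.3)–(1.5) close. It does not describe the magnetization vector, and it does not assert that observables which are not conserved relax to a local generalized Gibbs state. For a Gibbs initial state, the initial datum is the one defined by that state's own charges through (1.6).

**Remark 5.2.** The proof uses Sutherland's relation, the positivity of the $R$-matrix up to its first singularity, and the two-step fusion at that singularity. These properties have analogues for the $XXZ$ chain and for chains of higher rank. We expect the method to extend to those models, but we have not proved this here.
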